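\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sO}{\mathsf O}
\newcommand{\sS}{\mathsf S}
\newcommand{\bS}{\mathbf S}
\newcommand{\bO}{\mathbf O}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\tD}{\widetilde{\mathbf D}}
\newcommand{\tL}{\widetilde L}
\newcommand{\HC}{\mathbf{HC}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\newcommand{\uEnd}{\underline{\End}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
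\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Slodowy slices and Koszul duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nilpotent element of a simple Lie algebra and a nilpotent element of its Langlands dual determine two Slodowy slices in nilpotent orbit closures, one on each side. Every slice between special orbits arises in this way, together with its Lusztig--Spaltenstein dual, and the two slices are expected to be symplectic dual. We prove that the equivariant derived categories $\mathcal O$ of their quantizations are Koszul dual, for every pair of nilpotent elements in every type. The duality induces the Lusztig--Spaltenstein map on the associated varieties of simple modules. Such a duality was known when both elements are principal in Levi subalgebras. As a consequence, the Yoneda algebra of the equivariant category $\mathcal O$ of any parabolic Slodowy variety is formal, and its modules form the category $\mathcal O$ of the dual slice. The proof does not use the classification of nilpotent orbits case by case.
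\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dual slices}
Let $\g$ be a complex simple Lie algebra and $\g^\vee$ its Langlands dual. The Lusztig--Spaltenstein map $d$, in the form given in \cite{BV}, takes nilpotent orbits of either algebra to special nilpotent orbits of the other, and it reverses the closure order. For a nilpotent element $e$ in an $\mathfrak{sl}_2$-triple $\{e,h,f\}$, write $\cO_e$ for its orbit and $\mathcal S_e=e+\g^f$ for its Slodowy slice. Nilpotent elements $e\in\g$ and $e^\vee\in\g^\vee$ give two varieties
\begin{equation}\label{eq:slices}
\mathcal S_e\cap\overline{d(\cO_{e^\vee})}\subset\g
\qquad\text{and}\qquad
\mathcal S_{e^\vee}\cap\overline{d(\cO_e)}\subset\g^\vee .
\end{equation}
If $\cO'<\cO$ are special, $e\in\cO'$ and $e^\vee\in d(\cO)$, these are the slices of the degeneration $(\cO,\cO')$ and of its dual $(d(\cO'),d(\cO))$.

For adjacent orbits in type $A$, Kraft and Procesi \cite{KP} found that one of the two is a surface singularity $A_k$ and the other is the closure of the minimal orbit of $\mathfrak{sl}_{k+1}$. Juteau, Levy and Sommers \cite{JLS} classified the slices between adjacent special orbits in all types. Their tables show that, once the action of the component group is recorded, a surface singularity is usually paired with a minimal special orbit closure of the Langlands dual type. This leaves open what relates the two varieties \eqref{eq:slices} in general, when the orbits need not be adjacent and there is no table to consult.

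\subsection{Symplectic duality}
The expected answer is symplectic duality in the sense of Braden, Licata, Proudfoot and Webster \cite{BLPW}. Its central requirement is a Koszul duality between the categories $\mathcal O$ of quantizations of the two varieties. When $e$ and $e^\vee$ are both principal in Levi subalgebras, this follows from parabolic--singular duality \cite{BGS}, \cite{Ba}, together with \cite{Lo12} and \cite{We}. That case covers type $A$. It already misses the pair formed by the surface singularity $E_8$ and the minimal orbit closure $e_8$: the first has no Hamiltonian torus action, and the second has no symplectic resolution.

Losev, Mason-Brown and Matvieievskyi \cite[\S9.3]{LMM} predicted a symplectic duality for arbitrary $e$ and $e^\vee=0$, with $d(\cO_e)$ replaced by a finite cover. Later work has addressed the choice of cover \cite{MMY}, Hikita's conjecture \cite{HKM}, \cite{Ho}, Poisson deformations \cite{AT}, and quiver descriptions \cite{BHK}. We know of no earlier Koszul duality theorem for general nilpotent elements. Here we prove one for all pairs $(e,e^\vee)$. As in \cite{JLS}, we keep the orbit closures and record a finite group action, instead of passing to covers.

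\subsection{Category $\mathcal O$ for a slice}\label{ss:catO}
Let $G$ and $G^\vee$ be the simply connected groups with Lie algebras $\g$ and $\g^\vee$, and put $U=U(\g)$. Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, and declare the roots of $B$ to be negative. Let $\Pi$ be the set of simple reflections of the common Weyl group $W$. For $J\subset\Pi$ we have the parabolic subgroup $P_J\supset B$, its Levi factor $L_J$, and the nilradical $\mathfrak n_J$ of $\fp_J$. Conjugation by $w_0$ is denoted by $*$.

A \emph{Bala--Carter pair} for $\g$ is a pair $p=(K\subset J)$ such that $\fp_K\cap\fl_J$ is a distinguished parabolic subalgebra of $\fl_J$. There is then a triple $\{e,h,f\}$ in $\fl_J$, with $e$ distinguished and even there, such that $\fp_K\cap\fl_J$ is the sum of the nonnegative eigenspaces of $h$. Every nilpotent orbit contains such an $e$, and $e$ is principal in $\fl_J$ exactly when $K=\emptyset$. Let $\fu\subset\fl_J$ be the sum of the negative eigenspaces, and let $\chi=(e,\cdot)$.

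The finite $W$-algebra $\mathcal W_e$ quantizes $\mathcal S_e$, and $P_J$ determines a category $\mathcal O$ for it \cite{BGK}. We use the model of \cite[Theorem 4.1]{Lo12}. It consists of the finitely generated $\g$-modules on which the elements $x-\chi(x)$, for $x\in\fu\oplus\mathfrak n_J$, act locally nilpotently and have a finite-dimensional common kernel. We call these \emph{Whittaker modules}. Those killed by an ideal $\fJ\subset U$ correspond to the modules killed by the associated ideal $\fJ_\dagger\subset\mathcal W_e$.

Now let $q=(K'\subset J')$ be a Bala--Carter pair for $\g^\vee$, with nilpotent element $e^\vee$. Let $\lambda=\sum_{s\notin K'}\varpi_s$, a weight of $\g$. Take the simple $\fl_{J'}$-module of highest weight $\lambda-\rho$, induce it to a highest weight $\g$-module, and let $\fJ_q\subset U$ be the annihilator. Up to a character, $\fJ_q$ is induced from the special unipotent ideal of $U(\fl_{J'})$ attached to $e^\vee$. Its associated variety is therefore $\overline{d(\cO_{e^\vee})}$ \cite{BV}. So $\mathcal W_e/(\fJ_q)_\dagger$ quantizes the first slice in \eqref{eq:slices}, in the sense that this slice is its associated variety.

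Choose a finite subgroup $C$ of $Z_{L_J}(e,h,f)$ which maps onto $Z_{L_J}(e,h,f)/Z(L_J)$. If $K=\emptyset$ we may take $C=1$. In \S\ref{ss:clean} we define a natural $C$-equivariant Whittaker module $N$. Let $\sO(p,q)$ be the category of $C$-equivariant $U/\fJ_q$-modules of finite length whose composition factors occur in modules $V\otimes N$, with $V$ a finite-dimensional $G$-module. The last condition only restricts the equivariant structure: every simple Whittaker module killed by $\fJ_q$ is a summand of an object of $\sO(p,q)$ (Lemma \ref{lem:all}).

Finally, let $\bD(p,q)$ be the subcategory generated by $\sO(p,q)$, under shifts and colimits, in the derived category of all modules over $(U/\fJ_q)\rtimes C$. Exchanging $\g$ and $\g^\vee$ defines $\sO(q,p)$ and $\bD(q,p)$. Note that $q^*$ and $q$ give the same nilpotent orbit.

\subsection{Duality}
A \emph{derived injective hull} of a simple object $L$ is an object $I$ such that $\Hom^*(L,I)$ is one-dimensional and lies in degree zero, while $\Hom^*(L',I)=0$ for all other simple objects $L'$. Our main result is Theorem \ref{thm:main}. For all $p$ and $q$, it says the following.
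\begin{itemize}
\item The categories $\bD(p,q)$ and $\bD(q^*,p)$ have a common graded lift, on which their grading shifts are related by $\{1\}=(-1)[2]$.
\item Under this correspondence, the simple objects on the first side go, up to shift, to the derived injective hulls of the simple objects on the second side.
\item The resulting bijection between simple objects acts by $d$ on the associated varieties of their annihilators.
\end{itemize}
If $e^\vee$ is principal in a Levi subalgebra, the Yoneda algebra of the simple objects of $\sO(p,q)$ is formal, and $\sO(q^*,p)$ is its category of finite-dimensional modules (Corollary \ref{cor:parabolic}). The case $e^\vee=0$ gives an equivariant form of the Koszul duality implicit in the prediction of \cite{LMM}.

The derived formulation is forced on us, since the abelian categories need not be Koszul (\S\ref{sec:examples}). We treat only integral parameters. We also leave aside the part of the definition in \cite{BLPW} that compares tori with deformation spaces.

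\subsection{Outline of the proof}
To a Bala--Carter pair we attach an algebra object $b$ in the derived category of Soergel bimodules. Soergel bimodules can be realized as projective functors, and then $b$ becomes the quotient of an enveloping algebra by an induced ideal (\S\ref{sec:ideals}). They can also be realized as sheaves on the flag variety of the dual group. Our main new step is that $b$ then becomes the algebra which controls Whittaker modules (Proposition \ref{prop:rigid}). The theorem follows by taking bimodules over two such algebras in the graded principal block, on which the two realizations are exchanged (\S\ref{sec:block}).

The description of Whittaker modules by Harish-Chandra bimodules goes back to \cite{MiS} and \cite{We}. At the abelian level, their relation with parabolic category $\mathcal O$ is due to Losev \cite{Lo15}, and the corresponding subquotients of category $\mathcal O$ were studied in \cite{MS}. The exchange in \S\ref{sec:block} is known in other forms \cite{BGS}, \cite{RH}, \cite{MOS}, \cite{BY}. We prove the version we need.

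\section{Background material}\label{sec:background}

\subsection{Categories}\label{ss:cats}
Boldface categories are presentable stable $\C$-linear $\infty$-categories. Functors between them preserve colimits, and tensor products are derived. We use the following form of the Barr--Beck--Lurie theorem \cite[Chapter 1]{GR}.
\begin{enumerate}
\item[(B)] Let $\mathbf A$ be a monoidal category with compact unit, generated by dualizable objects, and let $m$ be a compact object of an $\mathbf A$-module category. Define the algebra $\uEnd(m)\in\mathbf A$ by $\Hom(x,\uEnd(m))=\Hom(x\otimes m,m)$. Then the subcategory generated by the objects $x\otimes m$ is equivalent, as a module category, to the category of right $\uEnd(m)$-modules in $\mathbf A$.
\end{enumerate}

A \emph{grading} on $\mathbf A$ is an action of graded vector spaces, with shift functor $(1)$. Base change to ungraded vector spaces gives the \emph{degrading} $v\colon\mathbf A\to\mathbf A^\circ$. This functor is conservative and preserves compact objects, and its image generates $\mathbf A^\circ$. Degrading commutes with passing to modules over an algebra. For compact $X$ we have
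\begin{equation}\label{eq:degrade}
\Hom^*(vX,vY)=\bigoplus_n\Hom^*(X,Y(n)).
\end{equation}
The formula also holds for modules $X,Y$ over a compact algebra $b$, provided that the underlying object of $X$ is compact and that $\Hom^i(b^{\otimes k}\otimes X,Y(n))$ vanishes for $i$ below a bound independent of $k$ and $n$. This follows from the bar resolution. It applies below because our algebras lie in the heart of a $t$-structure and our modules are bounded.

\subsection{Soergel bimodules}
Let $R=S(\mathfrak t)$, with $\mathfrak t$ in degree one, and let $\sS$ be the monoidal category of graded Soergel bimodules over $R$. For $K\subset\Pi$, the bimodule
\[
\theta_K=R\otimes_{R^{W_K}}R\,(\ell(w_K))
\]
is an algebra in $\sS$, with product given by the Demazure operator. Let $\bS$ be the derived category of modules over $\sS$. Its compact objects are the bounded complexes over $\sS$, and it satisfies the hypotheses of (B).

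Let $\bS_K$ be the category of $\theta_K$-bimodules in $\bS$, and let $\sS_K\subset\bS_K$ consist of the summands of the objects $\theta_KX\theta_K$ with $X\in\sS$. Then $\sS_K$ is the category of singular Soergel bimodules over $R^{W_K}$ \cite{Wi}, and $\bS_K$ is the derived category of $\sS_K$-modules. Every quotient of the unit in its heart is an algebra in a unique way. An algebra in $\bS_K$ is the same as an algebra in $\bS$ with a homomorphism from $\theta_K$.

Exchanging the two actions of $R$ is an anti-involution of $\sS$. It preserves all the algebras we use, and we apply it without comment to trade left actions for right actions. The corresponding objects for $\g^\vee$ are $R^\vee=S(\mathfrak t^*)$, $\sS^\vee$ and $\bS^\vee$. Their grading shift is written $\{1\}$.

\subsection{Harish-Chandra bimodules}\label{ss:HC}
Let $\HC$ be the derived category of $U$-bimodules whose adjoint action integrates to $G$. It satisfies the hypotheses of (B). Let $\lambda$ be a dominant integral weight with stabilizer $W_K$. We index central characters so that the trivial module has central character $\rho$, and we write $\HC_\lambda$ for the subcategory with generalized central character $\lambda$ on both sides.

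Soergel \cite{So92} identifies the projective functors at $\lambda$ with the completion of $\sS_K$. This gives a monoidal functor $\bS_K^\circ\to\HC_\lambda$. It is a $t$-exact equivalence on the objects whose cohomology is locally nilpotent for the augmentation ideal of $R^{W_K}$. Objects of finite length in $\bS_K$ are compact, since $U$ has finite global dimension.

The algebra $\theta_K\in\sS$ acts by translating from $\rho$ to $\lambda$ and back. Translation out of the wall is conservative. Hence $\theta_K$-modules with generalized central character $\rho$ are the same as objects with generalized central character $\lambda$.

\subsection{Localization}\label{ss:loc}
Put $U_K=\Gamma(G/P_K,\cD)$. It is the quotient of $U$ by the annihilator of the parabolic Verma module of type $K$ and highest weight $0$ \cite{BoB}. Beilinson--Bernstein localization \cite{BB} gives the following identifications.
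\begin{itemize}
\item The $U_K$-bimodules in $\HC$ form the category $\bD(P_K\backslash G/P_K)$ of equivariant $\cD$-modules, and tensor product becomes convolution. This is not $t$-exact.
\item The right $U_K$-modules in $\HC$ form the derived category of $(\g,P_K)$-modules. The equivalence is $-\otimes_{U_K}\delta$, where $\delta$ is the module of delta functions at the base point.
\item Restriction from $U_K$ to $U_\emptyset$ is pullback to $G/B$. So the algebra $U_K$ in $\bD(B\backslash G/B)$ is the dualizing complex $\omega_K$ of $P_K/B$.
\end{itemize}
For $w\in W$ let $L_w$ be the simple module in the principal block $\sO_0(\g)$ of $(\g,B)$-modules that corresponds to the Schubert variety of $w$. Thus $L_1=\delta$.

Equivariant cohomology identifies $\sS^\vee$ with the monoidal category of summands of sums of even shifts of the sheaves $\omega_{s_1}*\dots*\omega_{s_k}$ \cite{So01}, \cite{BY}. These are the even semisimple complexes. Between two of them, $\Hom^*$ is concentrated in even degrees and is free of finite rank over $R^\vee$. Its reduction modulo $R^\vee_+$ is $\Hom^*$ in the derived category of $\sO_0(\g)$ \cite{BGS}.

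A \emph{realization} is a monoidal functor of $\infty$-categories $\Xi\colon\sS^\vee\to\bD(B\backslash G/B)$ which takes $\one\{1\}$ to $\one[2]$, takes $\theta_s$ to $\omega_s$, and is bijective on $\Hom^0$. It extends to $\bS^\vee$. It takes $\theta_K$ to $\omega_K$ as an algebra. Indeed, $\Hom^i(\omega_K^{*n},\omega_K)$ is zero for $i<0$ and one-dimensional for $i=0$, so $\omega_K$ has only one algebra structure up to isomorphism. Passing to bimodules, we obtain a monoidal functor
\[
\Xi\colon\bS^\vee_K\longrightarrow\bD(P_K\backslash G/P_K).
\]
By adjunction it is again bijective on $\Hom^0$ between objects of $\sS_K^\vee$. It takes the indecomposable ones to shifts of the simple $\cD$-modules.

\section{Induced ideals}\label{sec:ideals}

Let $K\subset J\subset\Pi$. Let $\sS_K^J\subset\sS_K$ be the monoidal subcategory of singular Soergel bimodules for $W_J$, and let $\iota\colon\bS_K^J\to\bS_K$ be the induced fully faithful monoidal functor. Let $\sigma$ be the simple quotient of the unit in the heart of $\bS_K^J$, and put
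\[
b_{K,J}=\iota(\sigma).
\]
This is a compact algebra in $\bS_K$. We write $b_q\in\bS$ and $b_p\in\bS^\vee$ for the algebras attached to the pairs $q$ and $p$ of \S\ref{ss:catO}.

Put $\fl=\fl_J$ and $\lambda=\sum_{s\notin K}\varpi_s$. Let $M_\fl$ be the simple $\fl$-module of highest weight $\lambda-\rho$, let $M$ be the induced highest weight $\g$-module, and let $\fJ$ be the annihilator of $M$.

\begin{proposition}\label{prop:ideal}
The algebra $b_{K,J}$ is a quotient of the unit in the heart of $\bS_K$. Its image in $\HC_\lambda$ is $U/\fJ$.
\end{proposition}

\begin{proof}
View $\sS_K$ as a category of semisimple complexes on $G^\vee/P_K^\vee$. Then $\sS_K^J$ consists of those supported on $P_J^\vee/P_K^\vee$. The $*$-restriction $r$ to this subvariety is a hyperbolic restriction, so it preserves even semisimple complexes \cite{Br}. Hence $r$ is left adjoint to the inclusion of $\sS_K^J$, and $\iota$ is precomposition with $r$. In particular $\iota$ is $t$-exact, which proves the first claim. Moreover, after degrading, $\dim b_{K,J}(X)$ is the multiplicity $m(X)$ of the unit in $rX$.

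Write $\Delta(\nu)$ for the Verma module of highest weight $\nu-\rho$, and $\mathcal L(\cdot,\cdot)$ for the bimodule of $G$-finite linear maps. The module $\Delta(\lambda)$ is projective and $U$ maps onto $\mathcal L(\Delta(\lambda),\Delta(\lambda))$. Therefore $U/\fJ=\mathcal L(\Delta(\lambda),M)$. The value of this bimodule on a projective functor $X$ is $\Hom(X\Delta(\lambda),M)$. As $X\Delta(\lambda)$ is projective, the dimension of this space depends only on the character of $M$.

That character is a combination of the $\Delta(y\lambda)$ with $y\in W_J$, and the coefficients are the same as for $M_\fl$. The multiplicity of $\Delta(y\lambda)$ in $X\Delta(\lambda)$ is the total dimension of the stalk of $X$ at $y$. For $y\in W_J$ this is unchanged when $X$ is replaced by $rX$. Thus
\[
\dim\Hom_\g(X\Delta(\lambda),M)=\dim\Hom_\fl((rX)\Delta_\fl(\lambda),M_\fl)=m(X),
\]
where the last equality is the classification of projective functors \cite{BG}. Taking $X\in\sS_K^J$, we see that $U/\fJ$ restricts to $\sigma$. So the surjection from the unit onto $U/\fJ$ factors through $b_{K,J}$. The resulting map is an isomorphism by the dimension count.
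\end{proof}

\begin{lemma}\label{lem:gor}
Suppose $(K\subset J)$ is a Bala--Carter pair for $\g^\vee$. There are an integer $c$ and an invertible Harish-Chandra $U/\fJ$-bimodule $\Omega$ such that
\[
\RHom_U(U/\fJ,-)\cong\Omega\otimes_U-\,[-c]
\]
as functors to complexes of $U/\fJ$-modules.
\end{lemma}

\begin{proof}
The claim is that the dual of the degraded algebra $b_{K,J}$ is a shift of an invertible bimodule in the heart. Since $\iota$ is monoidal and $t$-exact, it is enough to prove this for $\sigma$. That is, we may replace $U/\fJ$ by $A=U(\fl)/I$, where $I$ is the maximal ideal with central character $\lambda$. Let $c$ be the codimension of its associated variety.

Let $Q$ be a finitely generated Harish-Chandra $A$-bimodule. Then $\Ext^j_{U(\fl)}(Q,U(\fl))$ is a Harish-Chandra bimodule killed on one side by $I$. It vanishes for $j<c$, and its support has codimension at least $j$. Since $I$ is maximal, it vanishes for all $j\ne c$. So $\Ext^c(-,U(\fl))$ is an exact duality, and it permutes the simple $A$-bimodules. Put $\Omega=\Ext^c(A,U(\fl))$.

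The ideal $I$ is special unipotent up to a character. Hence Harish-Chandra $A$-bimodules form the tensor category of representations of a finite group \cite{LMM}, \cite{MMY}. In particular $Q$ has a dual $Q^*$, and $\Ext^c(Q,U(\fl))=Q^*\otimes_A\Omega$. This is isomorphic to $A$ for some simple $Q$, so $\Omega$ is invertible.
\end{proof}

\section{Whittaker modules}\label{sec:whit}

Fix a Bala--Carter pair $p=(K\subset J)$ for $\g$. Put $P=P_K$ and $\fl=\fl_J$. Let $Y=P_J/P\subset G/P$, a partial flag variety of $L_J$.

\subsection{The basic module}\label{ss:clean}
The group $\exp\fu$ acts simply transitively on an open cell of $Y$.

\begin{lemma}\label{lem:clean}
At each point of $Y$ outside the open cell, $\chi$ is nonzero on the stabilizer in $\fu$.
\end{lemma}

\begin{proof}
A point of $Y$ is a parabolic subalgebra $\fp'\subset\fl$, with nilradical $\fu'$. The character $\chi$ vanishes on $\fu\cap\fp'$ exactly when $\fu'$ meets $e+\fu^\perp$. Now $\fu'\subset\overline{L_J\cdot e}$. The variety $e+\fu^\perp\cong\exp(\fu)\times(e+\fl^f)$ meets this closure only in $\exp(\fu)\cdot e$. So after conjugating by $\exp\fu$ we have $e\in\fu'$. Since $e$ is even, the moment map $T^*Y\to\overline{L_J\cdot e}$ is birational. Hence $\fp'$ is the base point.
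\end{proof}

Let $\epsilon=\cD_Y\otimes_{U(\fu)}\C_\chi$, with its natural action of $C$. On the open cell it is the exponential connection $e^\chi$. By the lemma, $\epsilon$ is both the $!$-extension and the $*$-extension of $e^\chi$, so it is simple. Also, every $(\exp\fu,\chi)$-equivariant complex on $Y$ is $\epsilon$ tensored with a complex of vector spaces, and $\Hom^*(\epsilon,\epsilon)=\C$. We regard $\epsilon$ as a $\cD$-module on $G/P$ and set
\[
N=\Gamma(G/P,\epsilon).
\]
This is a Whittaker module. It is induced from the $\fp_J$-module $\Gamma(Y,\epsilon)$, twisted by a character.

Let $\cG$ be a $P$-equivariant holonomic complex on a smooth $G$-variety $Z$. Since $Y$ is proper, $\epsilon*\cG$ is both the $!$-image and the $*$-image of $e^\chi\boxtimes\cG$ under the affine map $\exp(\fu)\times Z\to Z$. Hence $\epsilon*-$ is $t$-exact.

Let $\mathcal Y\subset\bD(P\backslash G/P)$ be the monoidal category of bounded holonomic complexes supported on $Y$. For $\cG\in\mathcal Y$ we can write
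\[
\epsilon*\cG=\mu(\cG)\otimes\epsilon .
\]
This defines a $t$-exact monoidal functor $\mu$ from $\mathcal Y$ to complexes of $C$-modules.

\begin{lemma}\label{lem:mu}
The quotient of the heart of $\mathcal Y$ by the kernel of $\mu$ is semisimple. If $\cG$ is a simple object other than the unit, then $\mu(\cG)^C=0$.
\end{lemma}

\begin{proof}
Put $A=\Gamma(Y,\cD)$. By \S\ref{ss:loc}, applied to $L_J$, the category $\mathcal Y$ has a second bounded $t$-structure. Its heart consists of the finitely generated Harish-Chandra $A$-bimodules. For such a bimodule $Q$, the complex $Q\otimes_A\Gamma(Y,\epsilon)=Q\otimes_{U(\fu)}\C_\chi$ lies in degree zero. Its space of Whittaker vectors is the bimodule $Q_\dagger$ over the $W$-algebra of $(\fl,e)$; see \cite[\S4]{Gi} and \cite[\S3.5]{Lo11}. We have $A_\dagger=\End(\epsilon)=\C$, so $\mu(Q)=Q_\dagger$.

Thus $\mu$ is exact for both $t$-structures. They therefore induce the same $t$-structure on the Verdier quotient $\mathcal Y/\ker\mu$, where $\mu$ is conservative. The heart of that quotient is the category of Harish-Chandra $A$-bimodules modulo those supported on the boundary of $L_J\cdot e$. By \cite[Theorem 1.3.1]{Lo11}, the functor $Q\mapsto Q_\dagger$ embeds it as a full subcategory, closed under subquotients, of the equivariant $A_\dagger$-bimodules. These are the representations of $Z_{L_J}(e,h,f)/Z(L_J)$, which is a quotient of $C$. Both claims follow.
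\end{proof}

\subsection{The algebra of the basic module}
The category $\HC$ acts on complexes of $U\rtimes C$-modules, and $N$ is a compact object there. Put $a=\uEnd(N)$. Since $N$ is a $U_K$-module, $a$ is an algebra in $\bD(P\backslash G/P)$, and
\[
\Hom^*(\cG,a)=\Hom^*(\epsilon*\cG,\epsilon)^C .
\]
The right side vanishes when $\cG$ is a $!$-extension from the complement of $Y$. So $a$ is supported on $Y$, and
\begin{equation}\label{eq:a}
\Hom^*(\cG,a)=\Hom^*_C(\mu(\cG),\C)\qquad\text{for }\cG\in\mathcal Y.
\end{equation}

\begin{proposition}\label{prop:rigid}
For every realization $\Xi$, the algebras $\Xi(b_p)$ and $a$ in $\bD(P\backslash G/P)$ are isomorphic. The image under $\mu$ of the cone of the unit $\one\to a$ lies in degrees $\geq1$.
\end{proposition}

\begin{proof}
Put $a'=\Xi(b_p)$. It lies in $\mathcal Y$, because $\sigma$ is compact. Let $\cG$ be a simple object of $\mathcal Y$. By the definition of $\sigma$, the space $\Hom^*(\cG,a')$ is spanned by the unit map when $\cG=\one$, and is zero otherwise. The same holds for $a$, by \eqref{eq:a} and Lemma \ref{lem:mu}. So any algebra homomorphism $a'\to a$ is an isomorphism, and it remains to construct one.

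The description of $\Hom^*(\cG,a')$ shows that $a'$ lies in degrees $\geq0$ and that $H^0(a')$ has socle $\one$. By Lemma \ref{lem:mu}, the inclusion $\one\subset H^0(a')$ splits modulo the kernel of $\mu$. A complement is represented by a subobject of $H^0(a')$ that does not contain the socle, so it is zero. Hence $\mu(H^0(a')/\one)=0$. If $\bar a$ is the cone of $\one\to a'$, it follows that $\mu(\bar a)$ lies in degrees $\geq1$. Since $\mu$ is monoidal, \eqref{eq:a} gives
\begin{equation}\label{eq:vanish}
\Hom^i(\bar a^{*n},a)=0\qquad\text{for } i>-n .
\end{equation}

A unital homomorphism $a'\to a$ is built one arity at a time \cite[\S4.1.6]{Lu}. The obstruction to extending the unit of $a$ to a map $a'\to a$ lies in $\Hom^1(\bar a,a)$. For $n\geq2$, the obstruction to passing from an $A_{n-1}$-morphism to an $A_n$-morphism lies in $\Hom^{2-n}(\bar a^{*n},a)$. All these groups vanish by \eqref{eq:vanish}.
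\end{proof}

A realization is constructed in \S\ref{sec:block}, independently of this section. So the last assertion of the proposition is available below.

\subsection{Simple modules}
Let $F=-\otimes_{U_K}N$, viewed by \S\ref{ss:loc} as a functor from complexes of $(\g,P)$-modules to complexes of $U\rtimes C$-modules. It is convolution with $\epsilon$, and it commutes with the action of $\HC$. If $F^R$ is its right adjoint, then $F^RF$ is convolution with $a$. Part (a) below should be compared with the results of \cite{Lo15}.

\begin{proposition}\label{prop:simples}
\textup{(a)} The functor $F$ is $t$-exact. If $L_0$ is simple, then $F(L_0)$ is zero or is simple with the same annihilator in $U$. The nonzero $F(L_0)$ are pairwise non-isomorphic, and they are the composition factors of the modules $V\otimes N$.

\textup{(b)} The category $\bD(p,q)$ is equivalent to the category of $(U/\fJ_q,a)$-bimodules in $\HC$.
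\end{proposition}

\begin{proof}
Write $L_0$ as the global sections of a simple $P$-equivariant twisted $\cD$-module on $G/B$, with dominant integral twist. Its convolution with $\epsilon$ lies in degree zero by \S\ref{ss:clean}. It is semisimple by the decomposition theorem for holonomic $\cD$-modules \cite{Mo}. Global sections are exact and take simple objects to simple objects or zero. So $F$ is $t$-exact and $F(L_0)$ is semisimple.

Suppose that $F(L_0)$ and $F(L_0')$ are nonzero. The complex $a*L_0'=F^RF(L_0')$ lies in degrees $\geq0$. Its image under $F$ is $\mu(a)\otimes F(L_0')$, and $H^0\mu(a)=\C$ by Proposition \ref{prop:rigid}. Hence $L_0'$ embeds in $H^0(a*L_0')$ with quotient killed by $F$. Therefore
\[
\Hom(F(L_0),F(L_0'))=\Hom(L_0,H^0(a*L_0'))=\Hom(L_0,L_0').
\]
So the nonzero $F(L_0)$ are simple and distinct.

Any ideal $I$ is the image of a bimodule map $V\otimes U\to U$. By exactness $F(IL_0)=I\,F(L_0)$, which gives the claim on annihilators. Finally, $V\otimes N=F(V\otimes\delta)$, and every simple $(\g,P)$-module occurs in some $V\otimes\delta$. This proves (a).

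By (B) and (a), the right $a$-modules in $\HC$ form the category generated by the modules $F(L_0)$. The $U/\fJ_q$-modules in this category are generated by the objects $(U/\fJ_q)\otimes_UF(L_0)$. These are bounded complexes with cohomology in $\sO(p,q)$. Conversely, every object of $\sO(p,q)$ is such a module. This proves (b).
\end{proof}

The next lemma justifies the definition of $\sO(p,q)$. It is not used in the proof of the theorem.

\begin{lemma}\label{lem:all}
Every simple Whittaker module with integral central character is a summand, as a $\g$-module, of some $F(L_0)$.
\end{lemma}

\begin{proof}
Such a module is a quotient of a module induced from a simple Whittaker module $M_0$ for $\fl$ \cite{Lo12}. The annihilators of $M_0$ and $\Gamma(Y,\epsilon)$ are primitive ideals with integral central character and associated variety $\overline{L_J\cdot e}$. They belong to the same two-sided cell, so they are the two annihilators of a simple Harish-Chandra bimodule $Q$.

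The degree zero part of $Q\otimes_{U(\fl)}\Gamma(Y,\epsilon)$ is nonzero, $C$-equivariant, and killed by the annihilator of $M_0$. By \cite[Theorem 1.2.2]{Lo11}, the group $C$ permutes transitively the simple Whittaker modules for $\fl$ with this annihilator. So $M_0$ occurs in $V_0\otimes\Gamma(Y,\epsilon)$ for some representation $V_0$ of $L_J$. Inducing, we see that the given module occurs in some $V\otimes N$. Now apply Proposition \ref{prop:simples}(a).
\end{proof}

\section{The two actions on the principal block}\label{sec:block}

We need the Koszul duality of $\sO_0(\g)$ as an equivalence of $\infty$-categories with two commuting actions, so that we can pass to bimodules. Let $X_w\in\sS^\vee$ be the indecomposable bimodule indexed by $w$, with any choice of grading.

\begin{proposition}\label{prop:block}
There is a category $\bO$ with commuting actions of $\bS$ and $\bS^\vee$, satisfying $\{1\}=(-1)[2]$, with the following properties.
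\begin{enumerate}
\item[(a)] Its degrading $v$ along $(1)$ is the derived category of $\sO_0(\g)$. There $\bS$ acts by projective functors, and $\bS^\vee$ acts by convolution through a realization.
\item[(b)] Its degrading $v^\vee$ along $\{1\}$ is the derived category of $\sO_0(\g^\vee)$. There $\bS^\vee$ acts by projective functors, and $\bS$ acts by convolution through the composite of $*$ and a realization.
\item[(c)] There is an object $\Lambda\in\bO$ such that $v(\Lambda X_w)$ is a shift of $L_w$ and $v^\vee(\Lambda X_w)$ is the injective hull of $L_{w_0w^{-1}}$, for all $w\in W$.
\end{enumerate}
\end{proposition}

The proof takes up this section. Put $\Lambda=b_{\emptyset,\emptyset}=\C\otimes_R\one\in\bS$. Let $\bO$ be the category of right $\Lambda$-modules in $\bS$, and let $\bC$ be the category of $\Lambda$-bimodules. Then $\bS$ and $\bC$ act on $\bO$ from the two sides. By \S\ref{ss:HC} and \S\ref{ss:loc}, the category $\bO^\circ$ is the derived category of $\sO_0(\g)$, and $\bC^\circ=\bD(B\backslash G/B)$. Define $\Lambda^\vee\in\bS^\vee$ and $\bC^\vee$ in the same way.

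\subsection{The first realization}\label{ss:Xi}
The algebra $b_s=b_{\emptyset,\{s\}}$ is a quotient of $\Lambda$. So it is an algebra in $\bC$, and by Proposition \ref{prop:ideal} it degrades to $\omega_s$. By \eqref{eq:degrade}, the morphisms between products of the $\omega_s$ acquire a second grading, compatible with composition and convolution. Call a morphism of cohomological degree $2n$ \emph{pure} if it lifts to a morphism $X\to Y(-n)[2n]$ in $\bC$. We claim that all morphisms are pure.

By \cite{EW}, it suffices to check polynomials, the four Frobenius structure maps of each $\omega_s$, and the braid morphisms. The unit of $\bS$ generates a copy of the derived category of graded $R$-modules, in which $\Lambda$ corresponds to $\C$. So $\End^*_\bC(\Lambda)=\Ext^*_{\C\otimes_R\C}(\C,\C)$. This is a polynomial ring on classes $\C\to\C(-1)[2]$, and hence polynomials are pure. The unit and the product of $\omega_s$ are pure by construction.

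Each remaining generator spans the space of morphisms of its cohomological degree, so it is homogeneous. Its second degree is then forced by a relation. The counit composed with the unit is a nonzero multiple of a simple root. The coproduct followed by a counit is the identity. A braid morphism composed with a unit is a Jones--Wenzl morphism, which is a nonzero expression in the preceding generators. This proves the claim.

It follows that the objects $b_{s_1}\otimes_\Lambda\dots\otimes_\Lambda b_{s_k}(-n)[2n]$ of $\bC$ have morphisms only in degree zero. Their sums and summands therefore form an ordinary monoidal category, and it is $\sS^\vee$. We obtain a monoidal functor
\[
\Xi\colon\bS^\vee\to\bC
\]
which is fully faithful on compact objects and takes $\{1\}$ to $(-1)[2]$. After degrading it is a realization. This proves (a), and the statement about $v$ in (c).

\subsection{The second description of $\bO$}
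The object $\Lambda\in\bO$ is compact. The objects $\Lambda X$, for $X\in\sS^\vee$, generate $\bO$, since their degradings include shifts of all simple modules. By \S\ref{ss:loc} and purity, $\Hom^*_\bO(\Lambda X,\Lambda)$ is the reduction of $\Hom_{\sS^\vee}(X,\one)$ modulo $R^\vee_+$, in degree zero. So the algebra $\uEnd(\Lambda)\in\bS^\vee$ is $\Lambda^\vee$. By (B), $\bO$ is the category of $\Lambda^\vee$-modules in $\bS^\vee$.

Thus the degrading of $\bO$ along $\{1\}$ is the derived category of $\sO_0(\g^\vee)$, with $\bS^\vee$ acting by projective functors. The commuting action of $\bS$ is given by a monoidal functor
\[
\Theta\colon\bS\to\bC^\vee .
\]
It takes $\one(1)$ to $\one\{-1\}[2]$.

\subsection{The second realization}
We first compute $\Theta(\theta_s)$. Its value on $X\in\sS^\vee$ is $\Hom^*_\bO(\Lambda X,\theta_s\Lambda)$. The module $\theta_sL_1$ has only $L_1$ and $L_s$ as composition factors. So $\Theta(\theta_s)$ lies in the subcategory of $\bS^\vee$ generated by the shifts of $\one$ and $X_s$.

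Translation to the $s$-wall kills $L_s$ and takes $L_1$ to a Verma module. By adjunction,
\[
\Ext^*(L_s,\theta_sL_1)=0,\qquad \Ext^*(L_1,\theta_sL_1)=\C .
\]
Hence $\Theta(\theta_s)$ is the quotient $b_{\emptyset,\{s\}}$ of $\Lambda^\vee$, which degrades to $\omega_s$.

Next we show that $\Theta$ is fully faithful on $\sS$. The unit $\one\to\theta_s$ and the counit $\theta_s\to\one(1)$ are nonzero on $L_1$. So $\Theta$ takes them to nonzero multiples of the unit and counit of $\omega_s$. Their composites, as $s$ varies, form a basis of the generators of $R$. Hence $\Theta$ maps $R$ isomorphically onto the endomorphism ring of the unit of $\bD(B^\vee\backslash G^\vee/B^\vee)$. For $X,X'\in\sS$, consider the map
\[
\bigoplus_n\Hom_\sS(X,X'(n))\longrightarrow\Hom^*(v^\vee\Theta X,v^\vee\Theta X').
\]
Both sides are graded free $R$-modules of finite rank. Modulo $R_+$, each is identified with $\bigoplus_n\Hom^*_\bO(X\Lambda,X'\Lambda(n))$ by evaluation on $\Lambda$. For the left side this follows from $\Lambda=\C\otimes_R\one$, and for the right side from \S\ref{ss:loc}. By Nakayama's lemma the map is bijective. So $\Theta$ degrades to a realization.

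At this point $v^\vee(\Lambda X_w)$ is an indecomposable projective functor applied to the simple Verma module. It is the indecomposable tilting module indexed by $w^{-1}$. We now compose $v^\vee$ with convolution by the costandard object $\nabla_{w_0}$. This equivalence commutes with projective functors, and it takes that tilting module to the injective hull of $L_{w_0w^{-1}}$ \cite{BBM}. It conjugates $\omega_s$ to $\omega_{s^*}$, because $Bw_0P_s=P_{s^*}w_0B$. This proves (b) and (c). \qed

\section{Duality}\label{sec:duality}

Let $p=(K\subset J)$ and $q=(K'\subset J')$ be Bala--Carter pairs for $\g$ and $\g^\vee$. For a simple object $L$ of either category $\sO$, let $\cO(L)$ be the open orbit in the associated variety of its annihilator. It is special, since the central character is integral.

\begin{theorem}\label{thm:main}
There is a category $\tD$ with two gradings, whose shifts satisfy $\{1\}=(-1)[2]$, and whose degradings are
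\[
\bD(p,q)\xleftarrow{\ v\ }\tD\xrightarrow{\ v^\vee\ }\bD(q^*,p).
\]
There are a bijection $L\mapsto L^!$ from the simple objects of $\sO(p,q)$ to those of $\sO(q^*,p)$, and objects $\tL\in\tD$, such that:
\begin{enumerate}
\item $v(\tL)$ is a shift of $L$, and \eqref{eq:degrade} holds for $v$ and the objects $\tL$;
\item $v^\vee(\tL)$ is a derived injective hull of $L^!$;
\item $\cO(L^!)=d(\cO(L))$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The category.} Let $\tD$ be the category of $(b_q,b_p)$-bimodules in $\bO$. Degrade along $(1)$ and use Proposition \ref{prop:block}(a). By Proposition \ref{prop:ideal} and \S\ref{ss:HC}, modules over $b_q$ become modules over $U/\fJ_q$. By Proposition \ref{prop:rigid}, modules over $b_p$ become modules over $a$. So the degrading is $\bD(p,q)$, by Proposition \ref{prop:simples}(b). The same argument, with Proposition \ref{prop:block}(b), shows that the degrading along $\{1\}$ is $\bD(q^*,p)$.

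\emph{Lifting a simple object.} By Proposition \ref{prop:simples}, we have $L=F(L_0)$ for a unique simple $(\g,P_K)$-module $L_0$, and $L_0$ is killed by $\fJ_q$. In turn $L_0$ is the translation to the $K'$-wall of a unique $L_w$, which is $P_K$-equivariant. So $w$ is longest in its $W_K$-coset, and $X_w$ is a $\theta_K$-module \cite{Wi}. Put
\[
\tL_0=\theta_{K'}\,\Lambda\,X_w .
\]
This is a $(\theta_{K'},\theta_K)$-bimodule in $\bO$ which lifts a shift of $L_0$.

Projective functors are exact, so the algebra $\uEnd(\tL_0)\in\bS_{K'}$ lies in degrees $\geq0$. The map from the unit to its $H^0$ factors through $b_q$, since $\fJ_q$ kills $L_0$. Hence $\tL_0$ is a $(b_q,\theta_K)$-bimodule, in a unique way. We define
\[
\tL=\tL_0\otimes_{\theta_K}b_p .
\]
The functor $F$ is extension of scalars from $U_K$ to $a$, so $v(\tL)$ is a shift of $L$. Formula \eqref{eq:degrade} holds by \S\ref{ss:cats}. This proves (1).

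\emph{The other degrading.} We follow these steps through $v^\vee$. The $\theta_K$-module $\Lambda X_w$ becomes an object on the $K$-wall for $\g^\vee$. Its translation out of the wall is the injective hull of $L_{w_0w^{-1}}$. By adjunction, it is itself the injective hull of the simple module $S$ obtained by translating $L_{w_0w^{-1}}$ to that wall.

Let $P^\vee\subset G^\vee$ be the parabolic subgroup of type $(K')^*$. Applying $\theta_{K'}$ becomes the left adjoint of the functor that forgets $P^\vee$-equivariance. Since $P^\vee/B^\vee$ is smooth and proper, this is also the right adjoint, up to a shift. So there is an integer $k$, independent of $L$, such that for every simple $(\g^\vee,P^\vee)$-module $S'$,
\[
\Hom^*(S',v^\vee\tL_0)=
\begin{cases}\C[k]&\text{if }S'\cong S,\\ 0&\text{otherwise.}\end{cases}
\]

Now let $F$ denote the functor of \S\ref{sec:whit} for $\g^\vee$ and $q^*$. The $b_q$-module structure on $\tL_0$ gives a complex $Z$ of equivariant $\g^\vee$-modules with $F^R(Z)=v^\vee\tL_0$. By construction,
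\[
v^\vee(\tL)=(U(\g^\vee)/\fJ_p)\otimes_{U(\g^\vee)}Z .
\]
Take $\Omega$ and $c$ from Lemma \ref{lem:gor} for $\fJ_p$. Tensoring with $\Omega$ over $U(\g^\vee)/\fJ_p$ permutes the simple objects of $\sO(q^*,p)$. Let $L'$ be one of them, and write $\Omega\otimes L'=F(S')$. Then
\begin{equation}\label{eq:final}
\Hom^*_{\bD(q^*,p)}(L',v^\vee\tL)
=\Hom^*(F(S'),Z)[c]
=\Hom^*(S',v^\vee\tL_0)[c],
\end{equation}
where the middle group is computed in equivariant $\g^\vee$-modules.

So \eqref{eq:final} is nonzero for at most one $L'$, and then it equals $\C[k+c]$. It is nonzero for some $L'$, because $v^\vee(\tL)\neq0$ and the simple objects generate $\bD(q^*,p)$. Call this object $L^!$. After composing $v^\vee$ with $[-k-c]$ we obtain (2).

\emph{The bijection.} The object $L^!$ determines $S$, hence $w$, hence $L$. So $L\mapsto L^!$ is injective. Let $n(p,q)$ be the number of simple objects of $\sO(p,q)$. Applying what we have proved to both $\g$ and $\g^\vee$ gives
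\[
n(p,q)\leq n(q^*,p)\leq n(p^*,q^*).
\]
The outer terms are equal, since $*$ is induced by an automorphism of $G$. Thus $L\mapsto L^!$ is bijective.

Finally, the functor $F$, translation to a wall, and tensoring with $\Omega$ preserve the associated variety of the annihilator of any simple module they do not kill. So $\cO(L)$ and $\cO(L^!)$ are the orbits attached to $L_w$ and $L_{w_0w^{-1}}$. Inversion preserves two-sided cells, and multiplication by $w_0$ induces $d$ on the corresponding special orbits \cite{BV}. This proves (3).
\end{proof}

\subsection{Parabolic Slodowy varieties}
Suppose that $K'=\emptyset$, so that $e^\vee$ is principal in a Levi subalgebra. Then $U/\fJ_q=\Gamma(G/P_{J'},\cD)$. The first side now quantizes the parabolic Slodowy variety $\mathcal S_e\times_\g T^*(G/P_{J'})$, for an arbitrary nilpotent element $e$. Let $E$ be the Yoneda algebra of the sum of the simple objects of $\sO(p,q)$, computed in $\bD(p,q)$.

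\begin{corollary}\label{cor:parabolic}
If $K'=\emptyset$, then $E$ is finite-dimensional and the dg algebra computing it is formal. The category $\sO(q^*,p)$ is equivalent to the category of finite-dimensional $E$-modules.
\end{corollary}

\begin{proof}
The algebras $b_q$ and $\Xi(\theta_{J'})$ in $\bC$ both degrade to $\omega_{J'}$, whose endomorphisms of degree zero are scalars. So they are isomorphic up to a grading shift, and comparing units shows that the shift is trivial. The algebra structures then agree, by the uniqueness noted in \S\ref{ss:loc}.

With the notation of the last proof, $X_w$ is now a $(\theta_{J'},\theta_K)$-bimodule. It is a summand of a free bimodule $\theta_{J'}X\theta_K$ with $X\in\sS^\vee$. Hence $\tL$ is a summand of the free bimodule $\Xi(\theta_{J'}Xb_p)$. Let $L'$ be another simple object, indexed by $w'$. Since $\Xi$ is fully faithful on compact objects, $\Hom^*(\tL,\tL'\{n\})$ is a summand of
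\[
\Hom^*_{\bS^\vee}\bigl(X,\;X_{w'}\otimes_{\theta_K}b_p\{n\}\bigr).
\]
The second argument lies in the heart. So these spaces lie in degree zero, and their sum over $n$ is finite-dimensional. Thus the dg algebra computing $E$ has a second grading for which its cohomology is diagonal, and so it is formal.

The algebra $\Gamma(G/P_{J'},\cD)$ has finite global dimension, so the objects $\tL$ are compact. Let $I$ be the sum of the $v^\vee(\tL)$. It is compact, hence bounded with cohomology of finite length. By \eqref{eq:degrade}, $\Hom^*(I,I)$ is $E$, placed in degree zero. By part (2) of the theorem, $\dim\Hom^{-i}(I,I)$ is the length of $H^i(I)$. Therefore $I$ lies in $\sO(q^*,p)$. It is an injective cogenerator there, with endomorphism algebra $E$.
\end{proof}

\subsection{Changing the chamber}
Suppose that $y\in W$ takes the simple roots in $J'$ to simple roots. Then $yq$ is another Bala--Carter pair for the orbit of $e^\vee$. Conjugation by the Rouquier complex of $y$ takes $\theta_s$ to $\theta_{ysy^{-1}}$ for $s\in J'$. It therefore takes $b_q$ to $b_{yq}$, and gives an equivalence between the two categories $\tD$. Under $v$, this equivalence comes from a complex of projective functors and changes the ideal $\fJ_q$. Under $v^\vee$, it comes from convolution with a costandard object and changes the parabolic subgroup that defines category $\mathcal O$. This is the counterpart of the exchange of twisting and shuffling functors in \cite{BLPW}.

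\section{Examples}\label{sec:examples}

\subsection{Both elements principal in Levi subalgebras}
If $K=K'=\emptyset$, we may take both finite groups to be trivial, and Corollary \ref{cor:parabolic} applies in both directions. Each abelian category is then the category of modules over the Yoneda algebra of the other. This is the previously known case.

\subsection{The subregular and minimal special orbits}
Let $\g$ be of type $D_n$, $E_n$ or $G_2$. Let $e$ be subregular and $e^\vee=0$. Then $p=(\{s\}\subset\Pi)$ for a simple reflection $s$. The slices \eqref{eq:slices} are a simple surface singularity and the closure of the minimal special orbit. By the proof of Corollary \ref{cor:parabolic}, $E$ is the algebra of the cell $2$-representation of $\sS^\vee$ for the one-sided cell of $s$. This is the zigzag algebra of a tree whose vertices are the elements of that cell \cite{KMMZ}.

For the pairs $D_n\leftrightarrow d_n$ and $E_n\leftrightarrow e_n$ of \cite{JLS}, the tree is the Dynkin diagram and $\fJ_p$ is the Joseph ideal. So one algebra describes both the extensions between finite-dimensional modules over the quantized surface and the category $\mathcal O$ of the minimal orbit. Zigzag algebras of these Dynkin diagrams are not Koszul \cite{HK}. This is why Theorem \ref{thm:main} is stated with derived injective hulls.

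For $G_2\leftrightarrow g_2^{sp}$ the tree is a path with five vertices. Here $C=\mathfrak S_3$, and five is the number of simple $\mathfrak S_3$-equivariant vector bundles on the set of four exceptional curves. Thus the action on the surface recorded in \cite{JLS} is visible in the ordinary category $\mathcal O$ of the dual orbit.

\subsection{Neither element principal in a Levi subalgebra}
In type $E_8$, take $e$ of type $E_6(a_3)$ and $e^\vee$ of type $E_8(a_7)$. The slices are those of the minimal special degenerations $(E_8(a_7),E_6(a_3))$ and $(D_6(a_1),E_8(a_7))$, labeled $g_2^{sp}$ and $10G_2$ in \cite{JLS}. Corollary \ref{cor:parabolic} applies in neither direction, and the duality for this pair requires Theorem \ref{thm:main} in its general form.

\end{document}
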